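\documentclass[reqno,12pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}
\parskip=\medskipamount

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Notation}[Thm]{Notation}
\newtheorem{Remark}[Thm]{Remark}
\newtheorem{Example}[Thm]{Example}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\A}{\mc{A}}
\newcommand{\B}{\mc{B}}
\newcommand{\HH}{\mc{H}}
\newcommand{\T}{\mc{T}}
\newcommand{\NC}{\mc{NC}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\cut}[1]{\left\Vert#1\right\Vert_{\mathrm{cut}}}
\newcommand{\row}[1]{\left\Vert#1\right\Vert_{\mathrm{row}}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\ip}[2]{\left\langle #1, #2 \right\rangle}

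\title[Operator-valued superconvergence]{Operator-valued superconvergence and the algebras generated by free convolution powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L54; Secondary 46L09, 60F05}

\begin{document}

\begin{abstract}
We prove that a sum of small $\B$-free random variables in a tracial probability space generates the same $C^\ast$-algebra as the $\B$-valued semicircular element with the same variance, provided that the variance has finite index. The isomorphism carries the sum close to the semicircular element in operator norm. This is an operator-valued and multivariate form of the superconvergence theorem of Bercovici and Voiculescu. In particular, if $(X_1, \ldots, X_d)$ is centered with identity covariance, then the sum of $n \geq C \Vert \sum X_i^2 \Vert$ free copies of it generates the free group factor $L(\mathbb{F}_d)$. The constant $C$ is universal, and the order of the threshold is optimal. The proof gives an explicit, dimension-free change of variables for tracial distributions with small free cumulants. It also yields a multivariate entropic central limit theorem with no regularity assumption on the summands.
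\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a compactly supported probability measure on $\mathbb{R}$ with mean zero and variance one. Let $S_n$ be the sum of $n$ free random variables with distribution $\mu$, divided by $\sqrt{n}$. Then $S_n$ converges in distribution to a semicircular variable. Bercovici and Voiculescu \cite{BV95} discovered that much more is true. However singular $\mu$ may be, the distribution of $S_n$ has a density for all large $n$. These densities converge uniformly, and their supports converge to $[-2,2]$. They called this phenomenon \emph{superconvergence}; see \cite{Wan10,CG13,BWZ18} for later developments.

In the operator-valued theory \cite{Voi95,Spe98}, the scalars are replaced by a unital $C^\ast$-algebra $\B$, and the expectation by a conditional expectation $E : \A \to \B$. The distribution of $X \in \A$ is the collection of its moments $E(b_0 X b_1 \cdots X b_m)$. For matrix algebras $\B$ this includes joint distributions of tuples. Such a distribution has no density, and it can rarely be computed. Anshelevich and Williams \cite{AW18} introduced $\B$-valued Jacobi parameters, which give Fock space models for most of the known examples. The simplest one is
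\begin{equation}
\label{Semicircle}
J \begin{pmatrix} 0, & 0, & 0, & \ldots \\ \alpha, & \alpha, & \alpha, & \ldots \end{pmatrix},
\end{equation}
the semicircular distribution with variance $\alpha$. They also showed that a free convolution of distributions with Jacobi parameters need not have Jacobi parameters. So these models do not describe a general sum of $\B$-free variables.

Our aim is to show that, after a change of generator, the model \eqref{Semicircle} describes every tracial sum of sufficiently small $\B$-free variables whose variance has finite index. Here is the case of identical summands. Let $X$ be centered and self-adjoint, with variance $\alpha(b) = E(XbX)$. Suppose that the bimodule spanned by $\B X \B$ has a finite Pimsner--Popa basis $e_1, \ldots, e_d$, which is automatic if $\B$ is finite dimensional. Put $K = \Vert \sum e_i e_i^\ast \Vert^{1/2}$, and let $s$ have the distribution \eqref{Semicircle}. We prove that for every $n \geq C K^2$ there is an expectation-preserving isomorphism
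\[
\Phi : C^\ast(\B, S_n) \to C^\ast(\B, s), \qquad \norm{\Phi(S_n) - s} \leq \frac{C K}{\sqrt{n}} \norm{\alpha(1)}^{1/2},
\]
where $C$ is universal. The general statement, for tuples and for summands with different distributions, is Theorem~\ref{Thm:Main}. For $\B = \mathbb{C}$ it implies that the sum of finitely many free copies of any tracial $d$-tuple with nondegenerate covariance generates $L(\mathbb{F}_d)$. The tuple may consist of commuting projections, or it may generate an algebra with no matrix approximations. We know of no earlier result of this kind, even for $d = 2$.

The closest earlier work falls into two groups. Rates in the operator-valued central limit theorem were obtained in \cite{MS13,JL20,BM23}. They do not require a trace or finite index, but they compare the two distributions approximately and do not identify the algebra of $S_n$. On the other hand, the free transport of Guionnet and Shlyakhtenko \cite{GS14} does produce isomorphisms with semicircular algebras; see \cite{Nel15,HN18,DGS21} for extensions, including operator-valued ones. It starts from a free Gibbs distribution with a given potential, which in \cite{GS14} must be close to quadratic in an $\ell^1$ norm on coefficients. A sum of free variables comes with cumulants rather than a potential. We construct the change of variables directly from the cumulants, and our estimates involve only operator norms. This is why the constants depend neither on $\B$ nor on $d$.

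Section~\ref{Section:Prelim} contains the preliminaries. In Section~\ref{Section:Products}, we encode a sequence of cumulants as a product on the Fock space. It is the product of the free Appell polynomials of Anshelevich \cite{Ans04}. In Section~\ref{Section:Circuits}, we find an explicit operator which orthogonalizes these polynomials and respects the product (Theorem~\ref{Thm:Formal}). It is a sum over planar circuits, with universal coefficients of modulus at most one. The cancellation behind it is the one in the theory of heaps of Cartier--Foata and Viennot \cite{CF69,Vie86}. The deformation argument is in the spirit of Moser's method, which was used for free transport in \cite{DGS21}.

Section~\ref{Section:Analytic} proves convergence. The norms are those of Buchholz's operator-valued Haagerup inequality \cite{Buc99}, and a network of tensors is estimated as a product of operators, as in \cite{MS12}. The result is Theorem~\ref{Thm:Transport}: every tracial sequence of small cumulants is realized by a generator of the semicircular algebra. The main theorem follows.

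In Section~\ref{Section:Examples} we derive a convergent expansion of $\Phi(S_n)$ in powers of $n^{-1/2}$, and convergence of free entropy at the rate $1/n$. Example~\ref{Ex:Sharp} shows that the threshold and the error above are optimal up to the value of $C$, and that the finite index hypothesis cannot be dropped. We have not tried to optimize the numerical constants.

\section{Preliminaries and semicircular variables}
\label{Section:Prelim}

Throughout, $\B$ is a unital $C^\ast$-algebra with a faithful tracial state $\tau$. A \emph{tracial probability space} is a unital $C^\ast$-algebra $\A \supset \B$ with a conditional expectation $E$ onto $\B$ such that $\tau \circ E$ is a faithful trace. Tensor products are algebraic and are taken over $\B$.

\subsection{Covariance modules}

\begin{Defn}
A \emph{covariance module} is a $\B$-bimodule $\HH$ with a conjugate-linear involution satisfying $(b x b')^\ast = b'^\ast x^\ast b^\ast$, and a bimodule map $\eta : \HH \otimes \HH \to \B$, such that:
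\begin{enumerate}
\item $\ip{x}{y} = \eta(x^\ast \otimes y)$ is a positive definite $\B$-valued inner product;
\item $\tau \eta(x \otimes y) = \tau \eta(y \otimes x)$;
\item (finite index) there is a \emph{basis} $e_1, \ldots, e_d \in \HH$, meaning that $x = \sum_i e_i \ip{e_i}{x}$ for all $x \in \HH$.
\end{enumerate}
\end{Defn}

The main example is a self-adjoint sub-bimodule of $\ker E$ with a basis, such as the span of $\B X \B$, with $\eta(x \otimes y) = E(xy)$.

Let $\HH_0 = \B$, $\HH_k = \HH^{\otimes k}$ and $\T = \bigoplus_k \HH_k$. The involution on $\T$ reverses the order of the factors. The summands are orthogonal, and $\ip{x \otimes u}{y \otimes v} = \ip{u}{\ip{x}{y} v}$. The tensor products of the $e_i$ form a basis of $\HH_k$, so $\HH_k$ is a finitely generated projective Hilbert $\B$-module. Hence every right module map $R : \HH_k \to \HH_l$ has an adjoint $R^\dagger$. Writing $1_p$ for the identity of $\HH_p$, we have $\norm{R \otimes 1_p} \leq \norm{R}$. If $R$ is a bimodule map, then also $\norm{1_p \otimes R} \leq \norm{R}$.

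A \emph{variable} is a $\ast$-preserving bimodule map $Y$ from $\HH$ to a tracial probability space. It extends to a homomorphism on the tensor algebra $\T$, and its \emph{moments} are the restrictions $\mu_m$ of $E \circ Y$ to $\HH_m$. We call $Y$ \emph{centered} if $\mu_1 = 0$, and \emph{standard} if in addition $\mu_2 = \eta$. We write $C^\ast(\B, Y)$ for the $C^\ast$-algebra generated by $\B$ and $Y(\HH)$. By faithfulness of the trace, the moments determine this algebra together with $E$. Finally, put
\[
\row{Y} = \Big\Vert \sum_i Y(e_i) Y(e_i)^\ast \Big\Vert^{1/2}.
\]
For $\B = \mathbb{C}$ and $\HH = \mathbb{C}^d$, a standard variable is a centered self-adjoint tuple with identity covariance, and $\row{Y}^2 = \Vert \sum Y_i^2 \Vert$.

\subsection{Forms and cumulants}

A \emph{form} of order $m$ is a bimodule map $\phi : \HH_m \to \B$. It is \emph{tracial} if $\phi(u^\ast) = \phi(u)^\ast$ and
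\[
\tau \phi(x_1 \otimes \cdots \otimes x_m) = \tau \phi(x_m \otimes x_1 \otimes \cdots \otimes x_{m-1}).
\]
Given forms $\phi_m$ of all orders and a non-crossing partition $\pi \in \NC(m)$, the form $\phi_\pi$ is defined by nested evaluation on the blocks of $\pi$. The \emph{cumulants} of a variable are the forms $\kappa_m$ determined by
\[
\mu_m = \sum_{\pi \in \NC(m)} \kappa_\pi, \qquad \text{equivalently} \qquad \kappa_m = \sum_{\pi \in \NC(m)} \mathrm{Moeb}(\pi, \hat{1}) \, \mu_\pi .
\]
They add when $\B$-free variables are added \cite{Spe98}. Both $\abs{\NC(m)}$ and $\abs{\mathrm{Moeb}(\pi, \hat{1})}$ are at most $4^m$ \cite{NS06}.

\begin{Lemma}
\label{Lemma:Rotation}
If all $\phi_m$ are tracial, then $\tau \phi_\pi(x_1 \otimes \cdots \otimes x_m)$ is unchanged when the letters and the partition are rotated together. In particular, $\tau \ip{u^\ast}{v} = \tau \ip{v^\ast}{u}$, and the cumulants of a variable are tracial.
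\end{Lemma}

\begin{proof}
Let $i_1 < \cdots < i_r = m$ be the block containing $m$. Evaluating the other blocks, we write our expression as $\tau \phi_r(b_1 x_{i_1} \otimes \cdots \otimes b_r x_m)$ with $b_j \in \B$. Moving $x_m$ to the front gives $\tau \phi_r(x_m \otimes b_1 x_{i_1} \otimes \cdots \otimes b_{r-1} x_{i_{r-1}} b_r)$, which is the same number. The second claim is the case of the nested pairing with $\phi_2 = \eta$. The last follows because the moments are tracial and the M\"obius function is invariant under rotation and reflection.
\end{proof}

\begin{Notation}
Let $\phi$ be a form of order $m = a + b$. Define the bimodule map $\phi^{a,b} : \HH_b \to \HH_a$ by
\[
\ip{u}{\phi^{a,b} v} = \phi(u^\ast \otimes v).
\]
It exists because $\HH_a$ has a basis. Put $\cut{\phi} = \max \{ \norm{\phi^{a,b}} : a, b \geq 1, \ a + b = m \}$. If $\phi$ is tracial, then
\begin{equation}
\label{Symmetries}
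(\phi^{a,b})^\dagger = \phi^{b,a}, \qquad (\phi^{a,b} v)^\ast = \phi^{a,b}(v^\ast).
\end{equation}
The first identity is immediate. The second holds because, by Lemma~\ref{Lemma:Rotation},
\[
\tau \ip{u}{(\phi^{a,b} v)^\ast} = \tau \ip{\phi^{a,b} v}{u^\ast} = \tau \phi(v^\ast \otimes u^\ast) = \tau \phi(u^\ast \otimes v^\ast).
\]
\end{Notation}

\subsection{Semicircular variables}

For $c \in \HH_k$ and $0 \leq i \leq k$, define the right module map $c_{[i]} : \HH_{k-i} \to \HH_i$ by linear extension of
\[
(u \otimes w)_{[i]} z = u \ip{w^\ast}{z}, \qquad u \in \HH_i, \quad w, z \in \HH_{k-i}.
\]
Put $\cut{c} = \max_i \norm{c_{[i]}}$. For $x \in \HH$, $\cut{x}^2$ is the larger of $\norm{\ip{x}{x}}$ and $\norm{\ip{x^\ast}{x^\ast}}$.

The \emph{Wick operator} $W(c) = \sum_i c_{[i]} \otimes 1$ acts on the Hilbert module completion of $\T$, the $i$th term being zero on tensors of degree less than $k - i$. Clearly
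\begin{equation}
\label{Wick-bound}
\norm{W(c)} \leq (k+1) \cut{c} \leq 2^k \cut{c}.
\end{equation}
We recall the following from \cite{Spe98,Shl99}. The map $s(x) = W(x)$ is the \emph{standard semicircular variable}: with $E(a) = \ip{1}{a 1}$, its only nonzero cumulant is $\kappa_2 = \eta$. The $\ast$-algebra generated by $\B$ and $s(\HH)$ is $W(\T)$, and
\[
W(f) W(g) = W(W(f) g), \qquad W(f)^\ast = W(f^\ast), \qquad E(W(f)^\ast W(g)) = \ip{f}{g}.
\]
By Lemma~\ref{Lemma:Rotation}, $\tau \circ E$ is a trace on $C^\ast(\B, s)$. It is faithful because the vector $1$ is cyclic. If $\HH$ is spanned by $\B X \B$, then $s(X)$ has the distribution \eqref{Semicircle}.

\section{Products associated to a sequence of cumulants}
\label{Section:Products}

In this section and the next, we fix tracial forms $\kappa_m$ of order $m \geq 3$, and put $\kappa_1 = 0$ and $\kappa_2 = \eta$. We do not assume that they are the cumulants of a variable. We write $\mu_m = \sum_{\pi \in \NC(m)} \kappa_\pi$.

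Let $t$ be a formal real parameter. For a partition without singletons, put $w(\pi) = \sum_{V \in \pi} (\abs{V} - 2)$. Given elementary tensors $f_1, \ldots, f_r$, call a non-crossing partition of the letters of $f_1 \otimes \cdots \otimes f_r$ \emph{admissible} if no block is contained in a single $f_i$. Define
\begin{align*}
\gamma_r^t(f_1, \ldots, f_r) & = \sum_{\pi \text{ admissible}} t^{w(\pi)} \kappa_\pi(f_1 \otimes \cdots \otimes f_r), \\
f \star_t g & = \sum_{f = f' \otimes f''} \ \sum_{g = g' \otimes g''} f' \, \gamma_2^t(f'', g') \otimes g''.
\end{align*}
In the second formula, each word is cut into two possibly empty parts in all ways. Both expressions extend multilinearly to $\T$, and are polynomials in $t$. By Lemma~\ref{Lemma:Rotation}, $\tau \gamma_r^t$ is invariant under cyclic permutations of its arguments.

\begin{Prop}
\label{Prop:Product}
\begin{enumerate}
\item
$\gamma_3^t(f, g, h) = \gamma_2^t(f \star_t g, h) = \gamma_2^t(f, g \star_t h)$.
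\item
For $f, g$ of positive degree,
\[
\gamma_2^t(g^\ast, f) = \sum t^{\sum_i (a_i + b_i - 2)} \ip{g}{(\kappa_{a_1 + b_1}^{a_1, b_1} \otimes \cdots \otimes \kappa_{a_l + b_l}^{a_l, b_l}) f},
\]
the sum being over all $a_i, b_i \geq 1$ with $\sum a_i = \deg g$ and $\sum b_i = \deg f$. In particular, $\gamma_2^0(g^\ast, f) = \ip{g}{f}$ and $f \star_0 g = W(f) g$.
\item
For $x \in \HH$, the product $x \star_1 f$ is $x \otimes f$ plus terms of degree less than $\deg f$. The components of $x_1 \star_1 (x_2 \star_1 (\cdots \star_1 x_m))$ of degree zero and one are
\[
\mu_m(x_1 \otimes \cdots \otimes x_m), \qquad \sum_{j=1}^m \mu_{j-1}(x_1 \otimes \cdots \otimes x_{j-1}) \, x_j \, \mu_{m-j}(x_{j+1} \otimes \cdots \otimes x_m).
\]
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\pi$ be admissible for $(f, g, h)$. Each block contained in the union of $f$ and $g$ meets both words. So these blocks are nested, and together they fill a final part $f''$ of $f$ and an initial part $g'$ of $g$. They form an admissible partition for $(f'', g')$, and the other blocks form an admissible partition for $(f' \otimes g'', h)$. This correspondence is a bijection. It gives the first equality in (a), and the other is proved in the same way.

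The blocks of an admissible partition for $(g^\ast, f)$ are nested, and each consists of an interval in $g^\ast$ and an interval in $f$. Listing them from the inside out gives (b).

For (c), note that $x \star_1 f = x \otimes f + \sum \kappa(x \otimes f') f''$, summed over $f = f' \otimes f''$ with $f'$ nonempty. It follows by induction that the iterated product is a sum over all subsets of the letters. The letters of the subset are retained, and each gap before, between or after them is replaced by its value under $\mu$. Indeed, the terms which retain $x_1$ come from $x_1 \otimes f$. The others come from the second sum, once the partitions of the first gap are sorted according to the block of $x_1$.
\end{proof}

\begin{Remark}
When the $\kappa_m$ are the cumulants of a variable $Y$, a tensor $f$ should be thought of as the corresponding free Appell polynomial in $Y$ \cite{Ans04}. Part (b) is then the Gram matrix of these polynomials. We will not need this interpretation.
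\end{Remark}

\section{Circuits and orthogonalization}
\label{Section:Circuits}

\subsection{Circuits}

Start with a row of $k$ wires. A \emph{gate} of type $(a,b)$, where $a, b \geq 1$ and $a + b \geq 3$, removes $b$ consecutive wires (its inputs) and puts $a$ new wires (its outputs) in their place. Its \emph{weight} is $a + b - 2$.

Suppose that two gates are applied in succession, and that the second uses no output of the first. Since the first has at least one output, the inputs of the second lie entirely on one side of it, and the two gates can be exchanged. A \emph{circuit} on $k$ wires is a finite sequence of gates, considered up to such exchanges. A gate is determined by its type and its input wires, so gates keep their identity under exchanges. We write $\abs{H}$ for the number of gates of a circuit $H$, and $w(H) \geq \abs{H}$ for their total weight. The number of wires at the end differs from $k$ by at most $w(H)$.

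The gates of $H$ are partially ordered by the transitive closure of the relation in which $B < B'$ if an output of $B$ is an input of $B'$. Any two linear extensions of a finite partial order are connected by exchanges of adjacent incomparable elements. So the sequences representing $H$ correspond to the linear extensions of this order. Consequently, the factorizations $H = H_2 H_1$, with $H_1$ applied first, correspond bijectively to the down-sets $H_1$ of $H$.

A \emph{layer} is a circuit, possibly empty, whose gates are pairwise incomparable. A \emph{pyramid} is a circuit $P$ with a unique minimal gate, denoted $\min P$. The up-sets of $H$ which are layers are the sets of maximal gates. The up-sets which are pyramids are the sets $B^\uparrow = \{ B' : B' \geq B \}$.

\begin{Lemma}
\label{Lemma:Count}
There are at most $2^k 16^m$ circuits of weight $m$ on $k$ wires.
\end{Lemma}

\begin{proof}
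Represent a circuit by always applying the leftmost of the remaining minimal gates. Let the $r$th gate have type $(a_r, b_r)$, and let it have $p_r$ wires to its left. There are $j + 1 \leq 2^j$ types of weight $j$, so there are at most $4^m$ sequences of types.

If $p_{r+1} + b_{r+1} \leq p_r$, then gate $r+1$ would have been applied before gate $r$. So the numbers $q_r = p_r + \sum_{i \leq r} (b_i - 1)$ are nondecreasing. Also $p_r + b_r \leq k + \sum_{i < r} (a_i - b_i)$, and therefore
\[
0 \leq q_r \leq k - 1 + \sum_{i < r} (a_i - 1) \leq k + m - 1.
\]
There are at most $m$ gates, so for given types there are at most $2^{k + 2m}$ such sequences.
\end{proof}

We let a gate of type $(a,b)$, with $p$ wires to its left and $q$ to its right, act as $1_p \otimes \kappa_{a+b}^{a,b} \otimes 1_q$. Exchanges do not affect the composition. So a circuit on $k$ wires defines a bimodule map on $\HH_k$, which we denote by the same letter and extend by zero to the other summands of $\T$. By \eqref{Symmetries}, $H^\dagger$ is given by the circuit turned upside down, and $f \mapsto (H f^\ast)^\ast$ is given by its mirror image.

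\subsection{The orthogonalizing operator}

For a gate $B$ of type $(a,b)$, put
\[
\omega(B) = \frac{b}{a+b} \, (a + b - 2).
\]
Define, with sums over layers $L$ and pyramids $P$ on any number of wires,
\[
\Gamma = \sum_L t^{w(L)} L, \qquad
\Theta = \sum_L t^{w(L)} \sum_{B \in L} \omega(B) L, \qquad
\Lambda = \sum_P (-1)^{\abs{P} - 1} t^{w(P)} \omega(\min P) P.
\]
These are formal power series in $t$ whose coefficients are adjointable maps on $\T$. Since $\kappa_2^{1,1}$ is the identity, Proposition~\ref{Prop:Product}(b) says that
\begin{equation}
\label{Gram}
\gamma_2^t(g^\ast, f) = \ip{g}{\Gamma f}.
\end{equation}

\begin{Lemma}
\label{Lemma:Pyramids}
$\Gamma \Lambda = \Theta$.
\end{Lemma}

\begin{proof}
Fix a circuit $H$. The coefficient of $t^{w(H)} H$ in $\Gamma \Lambda$ is the sum of $(-1)^{\abs{H} - \abs{L} - 1} \omega(B)$ over certain pairs $(B, L)$. Namely, $L$ is a set of maximal gates of $H$, and $H \setminus L$ is a pyramid with minimal gate $B$.

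Fix $B$. If it is not maximal in $H$, choose a maximal gate $B' > B$. Adding $B'$ to $L$, or removing it from $L$, preserves the condition and changes the sign. So these terms cancel. If $B$ is maximal, the condition forces $H \setminus L = \{ B \}$. This happens exactly when $H$ is a layer, and then the contribution is $\omega(B)$.
\end{proof}

The next identity is the reason for the choice of $\omega$.

\begin{Prop}
\label{Prop:Derivative}
For $r = 2, 3$ and $f_1, \ldots, f_r \in \T$,
\[
\sum_{i=1}^r \tau \gamma_r^t(f_1, \ldots, \Lambda f_i, \ldots, f_r) = t \frac{d}{dt} \tau \gamma_r^t(f_1, \ldots, f_r).
\]
\end{Prop}

\begin{proof}
We may take the $f_i$ to be elementary tensors. For an admissible $\pi$, put
\[
w_i(\pi) = \sum_{V \in \pi} \frac{\abs{V \cap f_i}}{\abs{V}} \, (\abs{V} - 2).
\]
We claim that
\begin{equation}
\label{One-slot}
\tau \gamma_r^t(f_1, \ldots, \Lambda f_i, \ldots, f_r) = \sum_{\pi \text{ admissible}} w_i(\pi) \, t^{w(\pi)} \, \tau \kappa_\pi(f_1 \otimes \cdots \otimes f_r).
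\end{equation}
By Lemma~\ref{Lemma:Rotation}, it is enough to treat $i = r$. If $r = 2$, then $\gamma_2^t(f_1, \Lambda f_2) = \ip{f_1^\ast}{\Theta f_2}$ by \eqref{Gram} and Lemma~\ref{Lemma:Pyramids}. A gate of type $(a,b)$ in a layer corresponds to a block of size $a + b$ with $b$ letters in $f_2$, so this is \eqref{One-slot}. If $r = 3$, write
\[
\gamma_3^t(f_1, f_2, \Lambda f_3) = \gamma_2^t(f_1 \star_t f_2, \Lambda f_3),
\]
and apply the case $r = 2$ together with the bijection in the proof of Proposition~\ref{Prop:Product}(a). The blocks absorbed into $f_1 \star_t f_2$ do not meet $f_3$, so they contribute nothing to $w_3(\pi)$. This proves \eqref{One-slot}. It remains to observe that $\sum_i w_i(\pi) = w(\pi)$.
\end{proof}

Define real numbers $c(H)$ by $c(H) = 1$ for empty circuits, and otherwise by
\begin{equation}
\label{Recursion}
c(H) = \frac{1}{w(H)} \sum_{B \in H} (-1)^{\abs{B^\uparrow}} \, \omega(B) \, c(H \setminus B^\uparrow).
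\end{equation}
They do not depend on $\B$, $\HH$ or the cumulants. Put
\[
U = \sum_H c(H) \, t^{w(H)} H = \sum_{m \geq 0} t^m U_m, \qquad V = U^\dagger \Gamma = \sum_{m \geq 0} t^m V_m.
\]

\begin{Thm}
\label{Thm:Formal}
\begin{enumerate}
\item
$\abs{c(H)} \leq 1$, and $V = \sum_H c'(H) \, t^{w(H)} H$ with $\abs{c'(H)} \leq 2^{w(H)}$.
\item
$U V = V U = 1$, and $U$, $U^\dagger$ and $V$ commute with the involution.
\item
For all $f, g \in \T$, we have $V(f \star_t g) = V f \star_0 V g$ as formal power series.
\end{enumerate}
\end{Thm}

\begin{proof}
Since $\sum_{B \in H} \omega(B) \leq w(H)$, induction in \eqref{Recursion} gives $\abs{c(H)} \leq 1$. The coefficient of $H$ in $U^\dagger \Gamma$ is a sum of numbers $c(\cdot)$, one for each set of minimal gates of $H$. This proves (a). The recursion is invariant under taking mirror images, so $U$, $U^\dagger$, $\Gamma$ and $V$ commute with the involution.

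The up-sets of $H$ which are pyramids are the $B^\uparrow$, so \eqref{Recursion} says that $t \frac{d}{dt} U = - \Lambda U$. By Proposition~\ref{Prop:Derivative} and the product rule, the series $\tau \gamma_r^t(U f_1, \ldots, U f_r)$ has derivative zero for $r = 2, 3$. Hence
\begin{equation}
\label{Invariance}
\tau \gamma_r^t(U f_1, \ldots, U f_r) = \tau \gamma_r^0(f_1, \ldots, f_r).
\end{equation}
For $r = 2$, this and \eqref{Gram} give $V U = U^\dagger \Gamma U = 1$. Since $U_0 = 1$, the series $U$ is invertible, and (b) follows.

Identity \eqref{Invariance} extends to arguments in $\T[[t]]$. So for $h \in \T$, using Proposition~\ref{Prop:Product}(a),
\[
\begin{split}
\tau \gamma_2^0(h, V f \star_0 V g) & = \tau \gamma_3^0(h, V f, V g) = \tau \gamma_3^t(U h, f, g) \\
& = \tau \gamma_2^t(U h, f \star_t g) = \tau \gamma_2^0(h, V(f \star_t g)).
\end{split}
\]
The bilinear form $\tau \gamma_2^0$ is nondegenerate, so (c) follows.
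\end{proof}

\section{Analytic estimates and the main theorem}
\label{Section:Analytic}

We first show that a gate is bounded for the norm which controls Wick operators. No factor depending on the size of the basis appears.

\begin{Lemma}
\label{Lemma:Gate}
Let $\phi$ be a tracial form of order $a + b$, where $a, b \geq 1$. Let $c \in \HH_{p + b + q}$ and $\tilde{c} = (1_p \otimes \phi^{a,b} \otimes 1_q) c$. Then $\cut{\tilde{c}} \leq \cut{\phi} \cut{c}$.
\end{Lemma}

\begin{proof}
It suffices to verify that
\[
\tilde{c}_{[i]} =
\begin{cases}
(1_p \otimes \phi^{a,b} \otimes 1_{i-p-a}) \, c_{[i - a + b]}, & i \geq p + a, \\
c_{[i]} \, (1_q \otimes \phi^{b,a} \otimes 1_{p-i}), & i \leq p, \\
(1_p \otimes \phi^{j, \, a + b - j}) \, (c_{[p+b]} \otimes 1_{a-j}), & i = p + j, \ 0 < j < a.
\end{cases}
\]
The first case is immediate, and the second follows from \eqref{Symmetries}. For the third, take $c = u \otimes v \otimes y$ with factors of degrees $p, b, q$, and take $z_1 \in \HH_q$, $z_2 \in \HH_{a-j}$. With $z = \ip{y^\ast}{z_1} z_2$, the two sides send $z_1 \otimes z_2$ to
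\[
u \otimes (\phi^{a,b} v)_{[j]} z \qquad \text{and} \qquad u \otimes \phi^{j, \, a+b-j}(v \otimes z),
\]
respectively. For $g \in \HH_j$ and $h = h' \otimes h'' \in \HH_j \otimes \HH_{a-j}$, Lemma~\ref{Lemma:Rotation} gives
\[
\tau \ip{g}{h_{[j]} z} = \tau \ip{(\ip{g}{h'} h'')^\ast}{z} = \tau \ip{z^\ast}{\ip{g}{h'} h''} = \tau \ip{g \otimes z^\ast}{h}.
\]
By linearity this applies to $h = \phi^{a,b} v$. Therefore
\[
\tau \ip{g}{(\phi^{a,b} v)_{[j]} z} = \tau \phi(z \otimes g^\ast \otimes v) = \tau \phi(g^\ast \otimes v \otimes z) = \tau \ip{g}{\phi^{j, \, a+b-j}(v \otimes z)},
\]
as required.
\end{proof}

Suppose now that
\begin{equation}
\label{Small}
\cut{\kappa_m} \leq \eps^{m-2} \qquad (m \geq 3).
\end{equation}
If $H$ is a circuit of weight $m$ and $f \in \HH_k$, then $H f$ has degree at most $k + m$, and $\cut{H f} \leq \eps^m \cut{f}$ by Lemma~\ref{Lemma:Gate}. We combine this with \eqref{Wick-bound}, Lemma~\ref{Lemma:Count} and Theorem~\ref{Thm:Formal}(a). For $f \in \HH_k$ and $x \in \HH$, we obtain
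\begin{align}
\norm{W(V_m f)} & \leq 4^k (64 \eps)^m \cut{f}, \label{Bound-V} \\
\norm{W(U_m^\dagger x)} & \leq 4 \, (32 \eps)^m \cut{x}, \label{Bound-U} \\
\norm{W(V_l U_m x)} & \leq 2 \cdot 16^m \cdot 4^{1+m} (64 \eps)^l \eps^m \cut{x} = 8 \, (64 \eps)^{l+m} \cut{x}. \label{Bound-VU}
\end{align}

\begin{Thm}
\label{Thm:Transport}
Let $(\kappa_m)_{m \geq 3}$ be tracial forms satisfying \eqref{Small} with $\eps \leq 2^{-7}$. Then
\[
Y(x) = \sum_{m \geq 0} W(V_m x)
\]
converges in norm, and defines a standard variable whose higher cumulants are the $\kappa_m$. Moreover,
\[
C^\ast(\B, Y) = C^\ast(\B, s), \qquad \norm{Y(x) - s(x)} \leq 2^9 \eps \cut{x}.
\]
\end{Thm}

\begin{proof}
Since $64 \eps \leq 1/2$, by \eqref{Bound-V} the series $\Psi(f) = \sum_m W(V_m f)$ converges absolutely in $C^\ast(\B, s)$ for every $f \in \T$. The map $\Psi$ is a $\ast$-preserving bimodule map and is the identity on $\B$. Its restriction to $\HH$ is $Y$. The estimate for $Y(x) - s(x)$ follows by summing \eqref{Bound-V} over $m \geq 1$.

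Apply $W$ to Theorem~\ref{Thm:Formal}(c). Recall that $f \star_t g$ is a polynomial in $t$, and that $W$ turns $\star_0$ into the operator product. All the series involved converge absolutely at $t = 1$, so
\begin{equation}
\label{Multiplicative}
\Psi(f \star_1 g) = \Psi(f) \Psi(g).
\end{equation}
A circuit maps tensors of positive degree to tensors of positive degree. So $E \Psi(f)$ is the component of $f$ of degree zero. By \eqref{Multiplicative} and Proposition~\ref{Prop:Product}(c), the moments of $Y$ are the $\mu_m$. Thus $Y$ has the prescribed cumulants.

By the same two statements and induction on the degree, $\Psi(\T)$ is contained in the algebra generated by $\B$ and $Y(\HH)$. Finally, the identity $V U = 1$ and the absolute convergence provided by \eqref{Bound-VU} give
\[
s(x) = \sum_{l, m \geq 0} W(V_l U_m x) = \sum_{m \geq 0} \Psi(U_m x) \in C^\ast(\B, Y). \qedhere
\]
\end{proof}

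It remains to verify \eqref{Small} for sums.

\begin{Prop}
\label{Prop:Cumulants}
Let $X_1, \ldots, X_n$ be centered $\B$-free variables whose sum $S$ is standard, and let $\delta = \max_j \row{X_j}$. Then the cumulants of $S$ satisfy \eqref{Small} with $\eps = 2^{12} \delta$.
\end{Prop}

\begin{proof}
Let $Z = X_j$ be one of the summands, with moments $\mu_k$. Its covariance $C_j = \mu_2^{1,1}$ is a positive bimodule map on $\HH$, and $\sum_j C_j = 1$.

Any $u \in \HH_k$ with $k \geq 1$ can be written as $\sum_i e_i \otimes u_i$, where $u_i = (\ip{e_i}{\cdot} \otimes 1) u$. Then
\[
Z(u)^\ast Z(u) \leq \delta^2 \sum_i Z(u_i)^\ast Z(u_i), \qquad \sum_i \ip{u_i}{R u_i} = \ip{u}{(1 \otimes R) u}
\]
for every bimodule map $R$ on $\HH_{k-1}$. Removing either all letters or all but the last in this way, we get
\begin{equation}
\label{Row}
E(Z(u)^\ast Z(u)) \leq \delta^{2k} \ip{u}{u}, \qquad E(Z(u)^\ast Z(u)) \leq \delta^{2k-2} \ip{u}{(1_{k-1} \otimes C_j) u}.
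\end{equation}
Fix $\theta > 0$, and let $D_j$ denote $(C_j + \theta)^{1/2}$ acting on the last letter of a tensor. By \eqref{Row} and the Cauchy--Schwarz inequality, $\mu_k : \HH_k \to \B$ has norm at most $\delta^k$, and $\mu_{a+b}^{a,b}$ has norm at most $\delta^{a+b}$. Composing these maps with $D_j^{-1}$ lowers the exponent by one, on each side where this is done.

Now let $m = a + b$ with $a, b \geq 1$, and let $\pi \in \NC(m)$. In $\mu_\pi(u^\ast \otimes v)$, evaluate first the blocks contained in $u^\ast$ or in $v$. The remaining blocks are nested. So, as in Proposition~\ref{Prop:Product}(b),
\[
\mu_\pi^{a,b} = R_1^\dagger \, (\mu_{a_1 + b_1}^{a_1, b_1} \otimes \cdots \otimes \mu_{a_l + b_l}^{a_l, b_l}) \, R_2,
\]
where $R_1$ and $R_2$ are compositions of maps $1 \otimes \mu_k \otimes 1$, and the middle factor is the identity of $\B$ if $l = 0$. The map $D_j^{-1}$ acts on the last letter of $v$. It therefore commutes past the other factors until it reaches the block containing that letter, and the same holds for $u$. Hence $\Vert D_j^{-1} \mu_\pi^{a,b} D_j^{-1} \Vert \leq \delta^{m-2}$.

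By M\"obius inversion, the $m$th cumulant of $X_j$, viewed as a map $\HH_b \to \HH_a$, equals $D_j M_j D_j$ with $\norm{M_j} \leq 16^m \delta^{m-2}$. Cumulants add, and $\sum_j D_j^2 = 1 + n \theta$. So the cumulants of $S$ satisfy
\[
\norm{\kappa_m^{a,b}} = \Big\Vert \sum_j D_j M_j D_j \Big\Vert \leq (1 + n \theta) \, 16^m \delta^{m-2}.
\]
Let $\theta \to 0$, and note that $16^m \leq (2^{12})^{m-2}$ for $m \geq 3$.
\end{proof}

\begin{Thm}
\label{Thm:Main}
Let $\HH$ be a covariance module over $\B$. Let $X_1, \ldots, X_n$ be centered $\B$-free variables in a tracial probability space, whose sum $S$ is standard. Suppose that
\[
\delta = \max_j \row{X_j} \leq 2^{-19}.
\]
Then there is a $\ast$-isomorphism $\Phi : C^\ast(\B, S) \to C^\ast(\B, s)$, equal to the identity on $\B$ and preserving $E$, such that
\[
\norm{\Phi(S(x)) - s(x)} \leq 2^{21} \delta \cut{x} \qquad (x \in \HH).
\]
It extends to an isomorphism of the von Neumann algebras generated in the GNS representations of the traces.
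\end{Thm}

\begin{proof}
By Lemma~\ref{Lemma:Rotation} and Proposition~\ref{Prop:Cumulants}, Theorem~\ref{Thm:Transport} applies to the cumulants of $S$. The resulting variable $Y$ has the same moments as $S$. Both traces are faithful, so $S(x) \mapsto Y(x)$ extends to the required isomorphism.
\end{proof}

\section{Consequences and concrete examples}
\label{Section:Examples}

We return first to the setting of the Introduction. For real $n \geq 1$, the convolution power $\mu^{\boxplus n}$ is the distribution whose cumulants are $n$ times those of $\mu$; see \cite{ABFN13}.

\begin{Cor}
\label{Cor:Powers}
Let $X$ be a centered self-adjoint element of a tracial probability space, with distribution $\mu$ and variance $\alpha$. Suppose that the span of $\B X \B$ has a basis $(e_i)$, and put $K = \Vert \sum e_i e_i^\ast \Vert^{1/2}$. Let $s$ have the Jacobi parameters \eqref{Semicircle}. There are polynomials $P_m \in \B \langle X \rangle$ of degree at most $m + 1$, with
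\[
\norm{P_m(s)} \leq 4 \, (2^{18} K)^m \norm{\alpha(1)}^{1/2},
\]
such that the following holds for every real $n \geq 2^{38} K^2$. The element
\[
Y_n = s + \sum_{m \geq 1} n^{-m/2} P_m(s)
\]
is self-adjoint, $\sqrt{n} \, Y_n$ has distribution $\mu^{\boxplus n}$, and $C^\ast(\B, Y_n) = C^\ast(\B, s)$.
\end{Cor}

\begin{proof}
Let $\HH$ be the span of $\B X \B$. By Proposition~\ref{Prop:Cumulants} with a single summand, the cumulants $\kappa_m$ of the inclusion of $\HH$ satisfy \eqref{Small} with $\eps = 2^{12} K$. Form the $V_m$ from these cumulants, and put $P_m(s) = W(V_m X)$. The bound is \eqref{Bound-V}. Replacing $\kappa_m$ by $n^{1 - m/2} \kappa_m$ replaces $V_m$ by $n^{-m/2} V_m$, and $\eps$ by $2^{12} K n^{-1/2}$. Now apply Theorem~\ref{Thm:Transport}.
\end{proof}

It follows that $\norm{P(Y_n) - P(s)} = O(n^{-1/2})$ for every $P \in \B \langle X \rangle$. For self-adjoint $P$, the same bound therefore holds for the Hausdorff distance between the spectra, and for the L\'evy distance between the scalar distributions, of $P(Y_n)$ and $P(s)$.

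\begin{Example}
The coefficients are computable from \eqref{Recursion}. The first is $P_1(s) = \frac{1}{3} W(\kappa_3^{2,1} X)$. For a single scalar variable with $\kappa_4 = 0$, the second is
\[
P_2(s) = - \kappa_3^2 \left( \tfrac{1}{18} s + \tfrac{2}{9} (s^3 - 2 s) \right).
\]
For finite dimensional $\B$, the corollary applies to every centered tracial distribution. In particular, it applies to the free convolution of two $\mathbb{C}^2$-valued Bernoulli distributions which is shown in \cite[Example 6.2]{AW18} to have no Jacobi parameters. Each high convolution power of that distribution generates an algebra which has another generator, with constant Jacobi parameters.
\end{Example}

Next, let $\B = \mathbb{C}$. Recall from \cite{Voi98} that elements $\xi_1, \ldots, \xi_d$ of $L^2(W^\ast(Y))$ are \emph{conjugate variables} for a tuple $Y$ if
\[
E(\xi_i Y_{j_1} \cdots Y_{j_m}) = \sum_{l : j_l = i} E(Y_{j_1} \cdots Y_{j_{l-1}}) \, E(Y_{j_{l+1}} \cdots Y_{j_m}).
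\]
The free Fisher information is then $\Phi^\ast(Y) = \sum \norm{\xi_i}_2^2$. For a standard tuple, the non-microstates free entropy satisfies
\begin{equation}
\label{Stam}
\frac{d}{2} \log \frac{2 \pi e \, d}{\Phi^\ast(Y)} \leq \chi^\ast(Y) \leq \frac{d}{2} \log (2 \pi e) = \chi^\ast(s);
\end{equation}
see \cite[Section 7]{Voi98}.

\begin{Cor}
\label{Cor:Tuples}
Let $(X_1, \ldots, X_d)$ be a centered self-adjoint tuple with identity covariance in a tracial probability space, and let $K^2 = \Vert \sum X_i^2 \Vert$. Let $S_n$ be the sum of $n$ free copies of it, divided by $\sqrt{n}$. If $n \geq 2^{38} K^2$, then:
\begin{enumerate}
\item
$C^\ast(S_n) \cong C^\ast(s_1, \ldots, s_d)$ and $W^\ast(S_n) \cong L(\mathbb{F}_d)$. Every self-adjoint polynomial in $S_n$ has connected spectrum.
\item
$S_n$ has conjugate variables in $C^\ast(S_n)$, and
\[
0 \leq \Phi^\ast(S_n) - d \leq 2^{44} \frac{d K^2}{n}, \qquad 0 \leq \chi^\ast(s) - \chi^\ast(S_n) \leq 2^{43} \frac{d K^2}{n}.
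\]
\end{enumerate}
\end{Cor}

\begin{proof}
Part (a) is Theorem~\ref{Thm:Main} with $\delta = K / \sqrt{n}$, together with the facts that $W^\ast(s_1, \ldots, s_d) \cong L(\mathbb{F}_d)$ \cite{VDN92} and that $C^\ast(s_1, \ldots, s_d)$ has no nontrivial projections \cite{HST06}.

For (b), identify $S_n$ with the variable $Y$ of Theorem~\ref{Thm:Transport}, where $\eps = 2^{12} K / \sqrt{n}$. Let $(e_i)$ be the standard basis of $\mathbb{C}^d$, and put $\xi_i = \sum_m W(U_m^\dagger e_i)$. By \eqref{Bound-U} and Theorem~\ref{Thm:Formal}(b), this is a self-adjoint element of $C^\ast(s) = C^\ast(Y)$, and $\norm{\xi_i - Y_i} \leq 2^{10} \eps$. Since $U V = 1$, we have
\[
E(\xi_i \Psi(f)) = \sum_{l,m} \ip{e_i}{U_m V_l f} = \ip{e_i}{f} \qquad (f \in \T).
\]
By \eqref{Multiplicative} and Proposition~\ref{Prop:Product}(c), the $\xi_i$ are conjugate variables. As $E(\xi_i Y_i) = E(Y_i^2) = 1$,
\[
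\Phi^\ast(Y) - d = \sum_i \norm{\xi_i - Y_i}_2^2 \leq 2^{20} \eps^2 d.
\]
The estimate for the entropy follows from \eqref{Stam}.
\end{proof}

For $d = 1$, convergence of the entropy goes back to \cite{Wan10,CG13}. For $d > 1$, a rate was obtained by Fathi and Nelson \cite{FN17} for summands which already have finite free Fisher information. Part (b) also makes the H\"older estimates of \cite{BM20} available for all non-constant self-adjoint polynomials in $S_n$.

\begin{Example}
\label{Ex:Sharp}
Suppose that $E : \A \to \B$ has a finite quasi-basis $(u_i)$, so that $a = \sum u_i E(u_i^\ast a)$ for all $a \in \A$. Then $\HH = \ker E$ has the basis $e_i = u_i - E(u_i)$, and $\sum e_i e_i^\ast = \sum u_i u_i^\ast - 1$. For a subfactor of finite index this gives $K^2 = [\A : \B] - 1$. So Theorem~\ref{Thm:Main} applies to $n$ free copies of $\ker E$ once $n$ exceeds a universal multiple of the index.

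This order cannot be improved. Take $\B = \mathbb{C}$ and $\A = \mathbb{C}^{d+1}$ with the uniform trace, so that $K^2 = d$. Let $p$ be a minimal projection, of trace $\beta = 1/(d+1)$. For $n \leq d$, the sum of $n$ free copies of $p$ has a kernel of trace at least $1 - n \beta > 0$. Its distribution is free binomial, and apart from isolated atoms it is carried by the interval with endpoints
\[
\big( \sqrt{1 - \beta} \pm \sqrt{(n-1) \beta} \big)^2 > 0.
\]
So $C^\ast(S_n)$ contains a nontrivial projection. Hence the isomorphism fails for every $n \leq K^2$.

The error is also of the right order. The unit vector $x = (d+1)(p - \beta)/\sqrt{d}$ has $E(S_n(x)^3) = (d-1)/\sqrt{dn}$, while $E(s(x)^3) = 0$. For $d \geq 2$ and $n \geq d$, it follows that $\norm{\Phi(S_n(x)) - s(x)}$ is at least a universal multiple of $K / \sqrt{n}$, for any trace-preserving $\Phi$.

Finally, take the direct sum over all $d$ of the elements $p - \beta$. This is a single bounded tracial variable over $\B = \ell^\infty(\mathbb{N})$. Cutting by minimal projections of $\B$ shows that none of its convolution powers generates an algebra isomorphic over $\B$ to the semicircular one. So the finite index hypothesis cannot be dropped. Neither can the trace, since the conclusion of Theorem~\ref{Thm:Main} forces $S$ to be tracial.
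\end{Example}

\begin{Example}
Theorem~\ref{Thm:Transport} also constructs new distributions. Let $\HH \neq 0$, and let $\phi$ be the fourth moment of $s$, which is a nonzero tracial form. For small $\theta > 0$, there are standard variables whose only nonzero higher cumulant is $\kappa_4 = \theta \phi$, respectively $\kappa_4 = - \theta \phi$. Neither is semicircular, but their free convolution is. Thus Cram\'er's theorem fails over every covariance module, as it does in the scalar case \cite{BV95}.
\end{Example}

\begin{Example}
Theorem~\ref{Thm:Transport} applies to variables which are not given as sums. The moments of $d$ standard $q$-Gaussian variables \cite{BS91} are sums over pairings $\sigma$ with weights $q^{\mathrm{cr}(\sigma)}$. Their free cumulants are the same sums restricted to connected pairings, since the weight is multiplicative over connected components.

A connected pairing of $2m$ points has at least $m - 1$ crossings, and at least one of its pairs passes through each cut. So the corresponding form has cut norm at most $d^{(m-1)/2}$. Also $\sum_\sigma 2^{-\mathrm{cr}(\sigma)} \leq 8^m$, because a $\frac{1}{2}$-Gaussian has norm $\sqrt{8}$. For $\abs{q} \leq 1/2$ and $m \geq 2$, this gives
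\[
\cut{\kappa_{2m}} \leq 8^m (2 \abs{q} \sqrt{d})^{m-1} \leq (2^7 \abs{q} \sqrt{d})^{m-1}.
\]
The isomorphism of \cite{GS14} between the $q$-Gaussian and semicircular algebras therefore holds in the range $\abs{q} \leq 2^{-21} / \sqrt{d}$.
\end{Example}

\end{document}
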